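# The fixed-point property for cones is subexponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a locally compact group has the fixed-point property for cones if and only if it has subexponential growth. This was open even for discrete groups. It follows that the property is stable under direct products, which answers a question of Monod. We also prove that the product of any two finitely generated groups of exponential growth contains a bi-Lipschitz binary tree. Hence a discrete group $G$ has the fixed-point property for cones if and only if $G\times G$ is supramenable.

## 1. Introduction

### Definitions

Groups act on functions by $(gf)(x)=f(g^{-1}x)$. Let $E$ be an invariant space of bounded functions on $G$, and let $0\ne f\in E_+$. Write $(E,f)$ for the space of those $h\in E$ such that $|h|$ is bounded by a finite sum of translates of $f$. An *invariant integral* on $(E,f)$ is a positive invariant linear functional $I$ with $I(f)=1$. If one exists, then $f$ has the *translate property*:
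$$\sum_{j=1}^n t_j\,g_jf\ge0\quad\Longrightarrow\quad\sum_{j=1}^n t_j\ge 0\qquad(t_j\in\mathbf R,\ g_j\in G).$$

The *fixed-point property for cones* (FPC) was defined by Monod [M1] for discrete groups and by Schiavo [S] for topological groups. It concerns representations on weakly complete proper convex cones in locally convex spaces. It asks for a non-zero fixed point in the cone whenever two conditions hold:

- some non-zero point of the cone has a bounded, right-uniformly continuous orbit map;
- finite sums of translates of one continuous functional dominate all continuous functionals.

We use this definition only through the main theorem of [S], which is due to Monod in the discrete case.

**Theorem (Monod, Schiavo).** *A topological group $G$ has FPC if and only if $(\mathcal C^b_{ru}(G),f)$ has an invariant integral for every non-zero bounded right-uniformly continuous function $f\geq0$.*

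A locally compact group with left Haar measure $m$ has *subexponential growth* if $m(V^n)^{1/n}\to1$ for every compact identity neighbourhood $V$. A discrete group is *supramenable* if no non-empty subset contains two disjoint piecewise translates of itself. For discrete groups, FPC implies supramenability [M1].

### Previous results

Subexponential growth implies FPC. This goes back to Jenkins [J]; see also [M1, S]. Schiavo proved the converse for connected groups and for compactly generated almost connected groups. He records the general converse as open, even for discrete groups. The converse also holds in classes where exponential growth forces a free subsemigroup, such as solvable groups [R] and elementary amenable groups [C].

Monod showed that FPC is stable under products with a group of subexponential growth, and Schiavo extended this to locally compact groups. Stability under arbitrary finite products is left open in [M1]; see also [BK].

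Rosenblatt [R] asked whether supramenable groups have subexponential growth, and whether they are closed under direct products. The first question is still listed as open in [K]. Monod [M2] conjectures that some supramenable group fails FPC.

A group fails to be supramenable exactly when it contains an injective Lipschitz image of the binary tree [KMR]. Such trees were known, for example, in non-amenable groups [BS], in solvable groups of exponential growth [R, CT], and in certain wreath products [BE].

### New results

**Theorem A.** *Let $G$ be a locally compact group and let $1<p<\infty$. The following are equivalent.*

- (a) *$G$ has subexponential growth.*
- (b) *$(L^\infty(G),f)$ has an invariant integral for every non-zero $f\in L^\infty(G)_+$.*
- (c) *$G$ has the fixed-point property for cones.*
- (d) *Every non-zero $f\ge0$ in $C_0(G)\cap L^p(G)$ has the translate property.*

The new implication is (d)⇒(a). The range of $p$ is sharp, since Haar measure shows that (d) holds for every $G$ when $p=1$.

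**Corollary B.**

1. *A finite direct product of locally compact groups with FPC has FPC.*
2. *FPC is a quasi-isometry invariant of compactly generated locally compact groups.*
3. *Let $G$ be any topological group with FPC, and let $\pi$ be a continuous homomorphism from $G$ to a locally compact group. Then $\overline{\pi(G)}$ has subexponential growth.*

The second theorem shows that, for discrete groups, it suffices to test indicator functions on $G\times G$.

**Theorem C.** *Let $\Gamma_0$ and $\Gamma_1$ be finitely generated groups of exponential growth. Then the infinite rooted binary tree has a bi-Lipschitz embedding into $\Gamma_0\times\Gamma_1$. In particular, $\Gamma_0\times\Gamma_1$ is not supramenable.*

**Corollary D.**

1. *A discrete group $G$ has FPC if and only if $G\times G$ is supramenable.*
2. *Rosenblatt's two questions have the same answer. That answer is negative if and only if Monod's conjecture holds.*
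3. *A finitely generated branch group is supramenable if and only if it has subexponential growth.*

We do not decide the common answer in D(2). Nor do we claim a growth characterization of FPC beyond locally compact groups.

## 2. A tree with an exponentially decaying flow

For finitely generated groups, the next lemma is known. It follows from Lyons's subperiodic geodesic spanning tree [L] and a theorem of Furstenberg [F]. We adapt Furstenberg's rescaling argument to locally compact groups. The depth of a vertex $x$ in a rooted tree is written $|x|$.

**Lemma 1.** *Suppose that the locally compact group $G$ does not have subexponential growth. Then there are an open identity neighbourhood $U$, a compact set $K$, a number $\lambda>1$, a locally finite tree with vertex set $T\subset G$ and root $e$, and a function $\theta:T\to(0,1]$, such that:*

- (T1) *$xy^{-1}\notin U$ for distinct $x,y\in T$;*
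- (T2) *every child of $x$ lies in $Kx$;*
- (T3) *$\theta(e)=1$, and $\theta(x)$ is the sum of $\theta$ over the children of $x$;*
- (T4) *$\theta(x)\le\lambda^{-|x|}$.*

*If $G$ is discrete with finite symmetric generating set $S\ni e$, one can take $K=S$ and any $\lambda$ with $1<\lambda<\lim|S^n|^{1/n}$.*

*Proof.* Choose a compact symmetric identity neighbourhood $V$ with $\limsup m(V^n)^{1/n}>1$. Choose an open, symmetric, relatively compact set $U\supset V$, and put $K=\overline U^{\,3}$. Call a set *separated* if it satisfies (T1). We first note:

> $(*)$ For compact $M$, the size of a separated subset of $Mx$ is bounded independently of $x$.

Indeed, cover $M$ by finitely many right translates of an open set $W$ with $WW^{-1}\subset U$. Each right translate of $W$ contains at most one point of a separated set.

Let $P\ni e$ be a maximal separated set, so that $G=UP$. Join distinct $x,y\in P$ when $yx^{-1}\in K$. By $(*)$, all degrees in this graph are at most some integer $q$. Let $P_N$ be its ball of radius $N$ about $e$.

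By induction, $V^N\subset UP_N$. Indeed, if $vux=u'y$ with $v\in V$, $u,u'\in U$ and $x,y\in P$, then $yx^{-1}\in K$. Taking inverses gives $m(V^N)\le |P_N|\,m(U)$. So there is $\lambda>1$ such that $|P_N|/\lambda^N\to\infty$ along a subsequence. We restrict $N$ to that subsequence. For the last assertion of the lemma, use instead $U=\{e\}$, $P=G$ and $K=S$.

Take a geodesic spanning tree of $P_N$ rooted at $e$. Let $w(x)$ be the number of descendants of $x$, including $x$. Choose $x_N$ maximizing $\lambda^{|x|}w(x)$. Comparison with the root gives
$$w(x_N)\ge |P_N|/\lambda^N\longrightarrow\infty .$$
On the subtree of descendants of $x_N$, put $\theta_N=w/w(x_N)$. Translate this subtree on the right by $x_N^{-1}$, so that its root is $e$. The translated tree satisfies (T1) and (T2). It satisfies (T4) by the choice of $x_N$. Also $\theta_N(e)=1$, and the summation identity in (T3) holds with error $1/w(x_N)$.

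Index the vertices of each tree by words $\alpha$ in $\{1,\dots,q\}$, so that children are indexed by one-letter extensions. Put $\theta_N(\alpha)=0$ for unused words. Let $\theta(\alpha)$ be the limit of $\theta_N(\alpha)$ along a free ultrafilter, and retain the words with $\theta(\alpha)>0$. They form a tree satisfying (T3) and (T4).

For each retained $\alpha$, the corresponding group elements lie in the compact set $K^{|\alpha|}$, so they converge along the ultrafilter. Conditions (T1) and (T2) are closed and pass to the limit. In particular, distinct words have distinct limits. ∎

For a finitely generated group of exponential growth, this already rules out FPC. Put $f(x)=\lambda^{|x|}\theta(x)$ on $T$ and $f=0$ elsewhere, so that $0\le f\le1$. Let $A_s$ be the set of $y\in T\setminus\{e\}$ whose parent is $s^{-1}y$. These sets are disjoint, and (T3) says that
$$\lambda f=\sum_{s\in S}s^{-1}(f\mathbf 1_{A_s}).$$
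An invariant integral would therefore give $\lambda\le1$.

The same construction recovers the exact growth rate. Write $f(A)=\sum_{x\in A}f(x)$.

**Proposition 2.** *Let $S\ni e$ be a finite symmetric generating set of $\Gamma$, and let $\omega=\lim|S^n|^{1/n}$. For $1\le p\le\infty$,*
$$\sup_{0\ne f\in\ell^p(\Gamma)_+}\ \inf_{\substack{A\text{ finite}\\ f(A)>0}}\frac{f(SA)}{f(A)}=\omega^{1-1/p}.$$

*Proof.* If the infimum is $\Lambda$ and $f(x)>0$, then
$$\Lambda^nf(x)\le f(S^nx)\le\|f\|_p|S^n|^{1-1/p}.$$
This proves the upper bound. The lower bound is trivial if $p=1$ or $\omega=1$.

Otherwise, take $1<\lambda<\omega$ and $1<\kappa<\lambda^{1-1/p}$. Put $f(x)=\kappa^{|x|}\theta(x)$ on $T$ and $f=0$ elsewhere. By (T3) and (T4), the restriction of $\theta$ to level $n$ has $\ell^p$-norm at most $\lambda^{-n(1-1/p)}$. Hence $f\in\ell^p$. Summing over the children of the points of $A\cap T$ gives $f(SA)\ge\kappa f(A)$. ∎

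## 3. Proof of Theorem A

The implications (b)⇒(c)⇒(d) follow from the Monod–Schiavo theorem, because $C_0(G)\subset\mathcal C_{ru}^b(G)\subset L^\infty(G)$.

### 3.1. The known implication (a)⇒(b)

We include the short proof. Let $V$ be a compact symmetric identity neighbourhood with $\int_Vf\,dm>0$, and let $0<t<1$. By (a), the function $w=\sum_{n\ge1}t^n\mathbf 1_{V^n}$ is integrable. It satisfies $tw\le gw\le t^{-1}w$ for $g\in V$. Put
$$I_{V,t}(h)=\frac{\int hw\,dm}{\int fw\,dm}.$$
Then $I_{V,t}(f)=1$, and
$$tI_{V,t}(h)\le I_{V,t}(gh)\le t^{-1}I_{V,t}(h)\qquad(h\ge0,\ g\in V).$$
As $V$ increases and $t\to1$, the net $I_{V,t}(h)$ is eventually bounded for each $h\in(L^\infty(G),f)$. Its limit along an ultrafilter containing the tails is an invariant integral.

### 3.2. The implication (d)⇒(a)

For a compactly supported signed Radon measure $a$, write $a*f=\int gf\,da(g)$. The translate property fails for $f$ exactly when $a*f\geq 0$ for some finitely supported $a$ with $a(G)<0$.

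**Lemma 3.** *Let $0\ne\varphi\in C_c(G)_+$, and let $H\subset G$ be dense. Let $a$ be a compactly supported signed Radon measure with $a(G)<0$. Then there is a signed measure $a'$, finitely supported in $H$, with $a'(G)<0$ and $a'*\varphi\ge a*\varphi$.*

*Proof.* Let $M$ be a compact neighbourhood of $\operatorname{supp}a$. By compactness, there is a positive measure $b$, finitely supported in $H$, with $b*\varphi\ge1$ on $M\operatorname{supp}\varphi$.

The map $g\mapsto g\varphi$ is continuous for the supremum norm. So Riemann sums give a measure $a_\eta$, finitely supported in $M\cap H$, with
$$a_\eta(G)=a(G),\qquad \|a_\eta*\varphi-a*\varphi\|_\infty\le\eta.$$
Both convolutions vanish outside $M\operatorname{supp}\varphi$. Take $a'=a_\eta+\eta b$ with $\eta>0$ small. ∎

The following proposition contains the implication (d)⇒(a).

**Proposition 4.** *Suppose that $G$ does not have subexponential growth, and let $1<p<\infty$. Then some non-zero $f\ge0$ in $C_0(G)\cap L^p(G)$ fails the translate property. The translations witnessing the failure can be chosen in any prescribed dense subgroup.*

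*Proof.* We will find a probability density $\varphi\in C_c(G)$, compactly supported probability measures $\rho_n$, a number $\kappa>1$ and a compactly supported signed measure $a$ with the following properties. Put $f_n=\varphi*\rho_n\in C_c(G)$.

- (i) The series $f=\sum_{n\ge0}\kappa^nf_n$ converges uniformly and in $L^p$.
- (ii) $a(G)<0$ and $a*f\ge0$.

This suffices. Indeed, the measure $a'$ of Lemma 3 satisfies $a'*f_n=(a'*\varphi)*\rho_n\ge a*f_n$ for every $n$. Hence $a'*f\ge0$.

We use two classical facts; see [EG] and [P, Chapter 4].

- If $G$ is not amenable, there is a probability density in $C_c(G)$ whose left convolution operator on $L^2(G)$ has norm less than $1$.
- If $G$ is amenable, $Q\subset G$ is compact and $\kappa>1$, there is a compact set $A$ with $m(QA)<\kappa\, m(A)$. This is Leptin's condition.

*Case 1: $G$ is not amenable.* We use a Green function, as in [M2]. Take $\varphi$ from the first fact. By interpolation, its left convolution operator on $L^p$ has norm $r<1$. Let $\rho_n$ have density $\varphi^{*(n+1)}$, whose $L^p$-norm is $O(r^n)$. Then $\|f_n\|_p=O(r^n)$. Since $f_n=\varphi^{*(n+1)}*\varphi$, Hölder's inequality also gives $\|f_n\|_\infty=O(r^n)$.

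So (i) holds for $1<\kappa<1/r$. The measure $a=\delta_e-\kappa\varphi m$ has total mass $1-\kappa<0$, and $a*f=f_0\geq0$.

*Case 2: $G$ is amenable.* Fix any probability density $\varphi\in C_c(G)$, and put $M=\operatorname{supp}\varphi$. Normalize the modular function by $m(Ax)=\Delta(x)m(A)$. For finitely supported $\rho_n$ we then have
$$f_n(y)=\sum_x\rho_n(x)\,\Delta(x)^{-1}\varphi(yx^{-1}).$$

We first construct random elements $X_n$, with finitely supported laws $\rho_n$, such that
$$X_{n+1}\in KX_n,\qquad\|f_n\|_\infty=O(\lambda^{-n}) \tag{1}$$
for some compact $K$ and some $\lambda>1$.

If $G$ is not unimodular, take $X_n=g^n$, where $\lambda=\Delta(g)>1$.

If $G$ is unimodular, use the tree of Lemma 1. Start at the root, and move from $x$ to its child $y$ with probability $\theta(y)/\theta(x)$. Then $\rho_n$ is the restriction of $\theta$ to level $n$. Only points of $T\cap M^{-1}y$ contribute to $f_n(y)$. So (1) follows from $(*)$ and (T4).

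Since $\|f_n\|_1=1$, we get $\|f_n\|_p=O(\lambda^{-n(1-1/p)})$. Fix $\kappa$ with $1<\kappa<\lambda^{1-1/p}$. Then (i) holds.

Let $Z$ have density $\varphi$ and be independent of $(X_n)$. Then $Y_n=ZX_n$ has density $f_n$, and $Y_{n+1}\in QY_n$, where $Q=MKM^{-1}$. Choose a compact set $A$ with $m(QA)<\kappa\, m(A)$.

Let $m_r(E)=m(E^{-1})$ be the right Haar measure. Put
$$\alpha=m_r|_{A^{-1}},\qquad\beta=m_r|_{A^{-1}Q^{-1}}.$$
For $k\in Q$ we have $\beta*\delta_k=m_r|_{A^{-1}Q^{-1}k}\ge\alpha$. Consequently $\beta*\delta_{Y_{n+1}}\ge\alpha*\delta_{Y_n}$. Taking expectations gives
$$\beta*f_{n+1}\ge\alpha*f_n .$$
This holds pointwise, because both densities are continuous. Multiplying by $\kappa^{n+1}$ and summing gives $\beta*f\ge\kappa\,\alpha*f$.

Thus $a=\beta-\kappa\alpha$ satisfies $a*f\ge0$, and $a(G)=m(QA)-\kappa\, m(A)<0$. ∎

This completes the proof of Theorem A.

*Proof of Corollary B.* Subexponential growth is stable under finite products. It is also a quasi-isometry invariant of compactly generated locally compact groups [CH, §3.D]. This proves (1) and (2).

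For (3), suppose that $\overline{\pi(G)}$ does not have subexponential growth. Apply Proposition 4 to this group and its dense subgroup $\pi(G)$. Then $f\circ\pi$ is a non-zero positive element of $\mathcal C^b_{ru}(G)$ without the translate property. This contradicts the Monod–Schiavo theorem. ∎

## 4. Binary trees in products

The proof of Theorem C has three steps. First we encode binary strings in each factor, at bounded average cost per bit. Next we obtain a bounded cost for every bit, by letting each factor record the input while the other catches up. Finally we pass to a subtree on which the encoding is bi-Lipschitz.

Fix finite symmetric generating sets $S_i\ni e$ of $\Gamma_i$. Use the right-invariant word metrics, and their maximum on the product. The *value* of a word $w=s_1\dots s_n$ is $\overline w=s_n\cdots s_1$. Thus appending a letter moves the value by at most $1$.

### 4.1. Encoding at bounded average cost

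**Lemma 5.** *Put $D=\max_i|S_i|$. There is $C\ge1$ such that, for $i=0,1$, there are a prefix-closed set $\mathcal L_i\subset S_i^*$ on which $w\mapsto\overline w$ is injective, and a map $c_i:\{0,1\}^*\to\mathcal L_i$, satisfying:*

- (C1) *if $u$ is a prefix of $u'$, then $c_i(u)$ is a prefix of $c_i(u')$;*
- (C2) *$|c_i(u)|\le C|u|$;*
- (C3) *$c_i$ is at most $D$-to-one on $\{0,1\}^n$, for every $n$.*

*Proof.* This is a form of arithmetic coding. Take the tree of Lemma 1 in $\Gamma_i$, with $K=S_i$. Identify each vertex with the word labelling the path to it from the root, and let $\mathcal L_i$ be the set of these words.

Assign to each vertex $x$ a half-open interval $E_x$ of length $\theta(x)$. Do this so that $E_e=[0,1)$ and the intervals of the children of $x$ partition $E_x$. Let $I_u$ be the dyadic interval with binary address $u$.

If $I_u\subset E_x$, then $2^{-|u|}\le\lambda^{-|x|}$. So there is a deepest such $x$, which we call $c_i(u)$. Properties (C1) and (C2) follow.

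If $c_i(u)=x$, then the interior of $I_u$ contains a point separating the intervals of two children of $x$. There are fewer than $D$ such points. This proves (C3). ∎

### 4.2. Bounded cost for every bit

**Proposition 6.** *There are constants $R,C'$ and a map $\Psi:\{0,1\}^*\to\Gamma_0\times\Gamma_1$, which is $R$-Lipschitz for the tree metric, such that*
$$\#\{v\in\{0,1\}^n:\Psi(uv)=g\}\le C'\,2^{3n/4} \tag{2}$$
*for all strings $u$, all $n\geq 0$ and all $g\in\Gamma_0\times\Gamma_1$.*

Choose $0<\varepsilon\le1/4$ with $(D+1)^{2C\varepsilon}\le2^{1/20}$. Then choose an integer $R\ge16C/\varepsilon$.

**The construction.** We read bits $u_1,u_2,\dots$, one in each round. "Time $t$" means the end of round $t$. We maintain two words $W_i\in S_i^*$, called *stacks*, and a list of *jobs* $J_0,\dots,J_d$.

The job $J_j$ has *depth* $j$ and uses stack $i=j\bmod2$. It has a *birth time* $b$ and a *base* $\beta$, which is the content of its stack at time $b$. Its *target* at time $t\ge b$ is the word
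$$\tau(t)=\beta\,c_i(u_{b+1}\dots u_t).$$
A job is *current* if its stack equals its target. At time $0$ both stacks are empty, and there is one job $J_0$, born at time $0$.

A *move towards* a word $\tau$ is defined as follows. If the stack is not a prefix of $\tau$, delete its last letter (a *pop*). If it is a proper prefix of $\tau$, append the next letter of $\tau$ (a *push*).

Round $t$ has two steps.

1. The job $J_d$, and also $J_{d-1}$ if $d\ge1$, moves its stack towards its own target for time $t$. It stops when it reaches the target or has made $R$ moves. These two jobs use different stacks.
2. If $d\ge1$ and $J_{d-1}$ is now current, remove $J_d$ from the list. Otherwise, if $J_d$ is not current, append a new job born at time $t$. In all other cases leave the list unchanged.

Step 2 does not alter the stacks. Define $\Psi(u_1\dots u_t)=(\overline{W_0},\overline{W_1})$, evaluated at time $t$. This map is $R$-Lipschitz.

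We need three properties of the construction.

**(F1)** *At every time, the last job is current.*

This follows from step 2, since a newborn job is current.

**(F2)** *Suppose that at some moment $J$ is the last job using its stack. Let $\pi$ be a common prefix of that stack and the target of $J$. Then $\pi$ remains a prefix of the stack as long as $J$ is on the list.*

During this period, only $J$ and jobs created later can move that stack. By (C1), $\pi$ is a prefix of all later targets of $J$. Inductively, it is also a prefix of the base, and hence of the targets, of every new job on that stack. A move towards a word never destroys a common prefix with that word. This proves (F2).

**(F3)** *While $J$ is on the list, neither its base nor a letter pushed by $J$ is ever popped. If $J$ is born at time $b$, it makes at most $C(t-b)$ pushes up to time $t$.*

This follows from (F2) and (C2).

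A job is *present* in a round if it is on the list at the start of that round.

**Lemma 7.** *Let $J$ have depth $j$ and birth time $b$, and suppose it is present in rounds $b+1,\dots,t$. Let $N_k$ be the number of these rounds in which a job of depth $j+k$ is present. Then $N_{k+1}\le\varepsilon N_k$ for all $k\ge0$.*

*Proof.* We use induction on $N_0=t-b$. The case $N_0=0$ is trivial.

For $k\ge1$, the rounds counted by $N_k$ split into the lifetimes of jobs of depth $j+k$, truncated at $t$. Each such lifetime is shorter than $N_0$. Applying the induction hypothesis to each of these jobs gives $N_{k+1}\le\varepsilon N_k$ for $k\ge1$. Hence
$$\sum_{k\ge0}N_k\le N_0+2N_1\le3N_0.$$

By (F3), $J$ and the deeper jobs make at most $3CN_0$ pushes in total during these rounds. Every letter popped by $J$ comes from one of those pushes. Also $J$ itself makes at most $CN_0$ pushes. So $J$ makes at most $4CN_0$ moves. Call a round *full* if $J$ makes $R$ moves in it. There are at most $4CN_0/R$ full rounds.

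Consider the $N_1-N_2$ rounds that start with $d=j+1$. Each of them is full, or else ends with the removal of the job of depth $j+1$. Every job so removed was created in a full round, and at most one job is created in each round. Therefore
$$N_1-N_2\le8CN_0/R.$$
Since $N_2\le N_1/2$, we obtain $N_1\le16CN_0/R\le\varepsilon N_0$. ∎

*Proof of Proposition 6.* It remains to prove (2), and we may assume $n\ge12$. Put $t_0=|u|$ and $t_1=t_0+n$. Consider an input $uv=u_1\dots u_{t_1}$ with $\Psi(uv)=g=(g_0,g_1)$.

*Step 1: some job has recorded a third of the new bits.* Let $J_0,\dots,J_d$ be the list at time $t_1$, with birth times $b_0<\dots<b_d$. Put $s_k=b_{k+1}-1$ for $k<d$, and put $s_d=t_1$. At time $s_k$ the job $J_k$ is last, so it is current by (F1).

For $k<d$, Lemma 7 gives $t_1-b_{k+1}\le\varepsilon(t_1-b_k)$. Hence, for every $k\le d$,
$$s_k-b_k\ge(1-\varepsilon)(t_1-b_k)-1. \tag{3}$$

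Let $j$ be the largest index with $b_j\le t_0$. If $s_j-t_0\ge n/3$, put $(J,r,s)=(J_j,t_0,s_j)$. Otherwise $j<d$ and $b_{j+1}<t_0+n/3+1$. In that case put $(J,r,s)=(J_{j+1},b_{j+1},s_{j+1})$. Then (3) gives
$$s-r\ge\tfrac34\left(\tfrac{2n}3-1\right)-1\ge\tfrac n3.$$

In both cases the following hold:

- $t_0\le r\le s\le t_1$ and $s-r\ge n/3$;
- $J$ is on the list at all times from $r$ to $t_1$, and it is last at time $s$;
- if $s<t_1$, a successor $J'$ of $J$ is born at time $s+1$ and is still on the list at time $t_1$.

*Step 2: few other letters lie on top of this record.* Let $J$ have birth time $b$, base $\beta$ and stack $i$. Write its stack at time $t_1$ as $\beta wz$, where $\beta w$ is the longest common prefix of that stack and the target of $J$. Then $w\in\mathcal L_i$.

At time $s$, the stack was exactly $\beta w'$, where $w'=c_i(u_{b+1}\dots u_s)$. By (F2), $w'$ is a prefix of $w$. Moreover $|w|-|w'|\le Rn$.

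Every letter of $z$ was pushed after time $s$. None was pushed by $J$, since by (F2) those letters lie in $\beta w$. So $z$ is empty if $s=t_1$. If $s<t_1$, all its letters were pushed by jobs deeper than $J'$. Apply Lemma 7 to $J'$ and use (F3). In either case,
$$|z|\le Cn\sum_{k\ge1}\varepsilon^k\le2C\varepsilon n.$$

*Step 3: counting.* Given $u$ and $g$, we recover $v$ from the following choices.

1. Choose $r$, $s$ and the depth of $J$. If $d_0$ is the depth of the last job at time $t_0$, then the depth of $J$ lies in $[d_0-n,d_0+1]$, since at most one job is removed in each round. So there are at most $(n+2)^3$ choices.
2. Choose the bits in positions $(t_0,r]\cup(s,t_1]$. There are at most $2^{2n/3}$ choices. The list at time $r$ is now determined, and so are $b$, $\beta$ and $i$.
3. Choose $z$. There are at most $(D+1)^{2C\varepsilon n}\le2^{n/20}$ choices. The equation $g_i=\overline z\,\overline w\,\overline\beta$ now determines $\overline w$, and hence $w\in\mathcal L_i$.
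4. Choose the prefix $w'$ of $w$. There are at most $Rn+1$ choices.
5. Choose the bits in positions $(r,s]$. By (C3), there are at most $D$ choices.

The total is at most $D(n+2)^3(Rn+1)\,2^{(2/3+1/20)n}$. Since $2/3+1/20<3/4$, this proves (2). ∎

### 4.3. Extracting a bi-Lipschitz tree

The next proof uses a potential function to avoid forbidden sets, in the spirit of [Mi].

**Lemma 8.** *Let $X$ be a connected graph of bounded degree. Suppose that an $R$-Lipschitz map $\Psi:\{0,1\}^*\to X$ satisfies (2). Then the rooted binary tree has a bi-Lipschitz embedding into $X$.*

*Proof.* Choose $Q\ge2$ such that every ball of radius $r$ has at most $Q^r$ vertices. Define $\delta$ by $Q^\delta=2^{1/10}$, and put $M=\lceil2R/\delta\rceil$. Choose an integer $L\ge30$ with
$$C'\le2^{L/20},\qquad 2^MQ\le2^{L/10}.$$

For a string $x$, put $Z_k(x)=\Psi(xv)$, where $v$ is uniform in $\{0,1\}^{kL}$. By (2),
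$$\mathbf P(Z_k(x)=g)\le2^{-kL/5}\qquad(k\ge1). \tag{4}$$
For a sequence $B=(B_k)_{k\ge0}$ of subsets of $X$, define
$$\Phi(x,B)=\sum_{k\ge0}2^k\,\mathbf P(Z_k(x)\in B_k).$$

We first record a selection rule. Suppose that $\Phi(x,B)<1$. For each $k\ge1$, enlarge $B_k$ by at most $2\cdot2^{kL/10}$ vertices, and call the resulting sequence $B'$. By (4),
$$\Phi(x,B')<1+2\sum_{k\ge1}2^{k}\,2^{-kL/10}<2.$$
The average of $\Phi\big(xv,(B'_{k+1})_{k\ge0}\big)$ over $v\in\{0,1\}^L$ is at most $\Phi(x,B')/2$. So some $v\in\{0,1\}^L$ satisfies
$$\Phi\big(xv,(B'_{k+1})_{k\ge0}\big)<1. \tag{5}$$

**Claim.** Suppose that $\Phi(x,B)<1$, and let $h\ge0$. Then there is a map $\sigma:\{0,1\}^{\le h}\to\{0,1\}^*$ with the following properties. It satisfies $\sigma(\varnothing)=x$, and each $\sigma(\alpha i)$ extends $\sigma(\alpha)$ by $L$ bits. Moreover, $F=\Psi\circ\sigma$ satisfies, wherever the terms are defined:

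1. $F(\alpha)\notin B_{|\alpha|}$;
2. $d(F(\alpha),F(\alpha\gamma))>\delta L|\gamma|$ for $\gamma\ne\varnothing$;
3. $d(F(\alpha0\gamma),F(\alpha1\gamma'))>|1\gamma'|$ whenever $|0\gamma|\le M|1\gamma'|$.

We prove the claim by induction on $h$. For $h=0$, the inequality $\Phi(x,B)<1$ implies $\Psi(x)\notin B_0$.

Let $h\ge1$. For each $k\ge1$, add to $B_k$ the ball of radius $\delta Lk$ about $\Psi(x)$. This adds at most $2^{kL/10}$ vertices. Use (5) and the induction hypothesis to construct the subtree below $0$.

Next, for each $k\geq 1$, also add to $B_k$ the balls of radius $k$ about the constructed points $F(0\gamma)$ with $|0\gamma|\le Mk$. This adds at most $2^{Mk}Q^k\le2^{kL/10}$ further vertices. The two enlargements together are within the allowance of the selection rule. Use (5) and the induction hypothesis again to construct the subtree below $1$.

Property 1 holds by construction. The enlargements ensure properties 2 and 3 for $\alpha=\varnothing$, and induction ensures them for all other $\alpha$. This proves the claim.

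Apply the claim with $x=\varnothing$ and all $B_k$ empty. For each $h$ there are only finitely many possible maps $\sigma$. So König's lemma gives an $RL$-Lipschitz map $F$ on the whole binary tree that satisfies properties 2 and 3.

It remains to bound distances from below. For comparable vertices, use property 2. Otherwise write the two vertices as $\alpha0\gamma$ and $\alpha1\gamma'$, and put $k'=|0\gamma|$ and $k=|1\gamma'|$. Their distance in the tree is $k+k'$.

If $k'\le Mk$, property 3 shows that their images are at distance at least $(k+k')/(M+1)$. If $k'>Mk$, property 2 and the Lipschitz bound show that this distance is at least
$$\delta Lk'-RLk\ge\tfrac12\delta Lk'\ge\tfrac14\delta L(k+k').$$
Thus $F$ is bi-Lipschitz. ∎

*Proof of Theorem C.* Proposition 6 and Lemma 8 give a bi-Lipschitz embedding $F$. Let $A$ be its image. The maps $F(\alpha)\mapsto F(\alpha0)$ and $F(\alpha)\mapsto F(\alpha1)$ are injections of $A$ into itself with disjoint images. They are piecewise left translations, because the elements $F(\alpha i)F(\alpha)^{-1}$ lie in a finite ball. So $\Gamma_0\times\Gamma_1$ is not supramenable. ∎

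*Proof of Corollary D.* (1) If $G$ has FPC, then so does $G\times G$ by Corollary B. Hence $G\times G$ is supramenable.

If $G$ does not have FPC, then by Theorem A it has a finitely generated subgroup $\Gamma$ of exponential growth. Theorem C gives a paradoxical subset of $\Gamma\times\Gamma\subset G\times G$.

(2) If all supramenable groups have subexponential growth, then the two classes coincide, so supramenable groups are closed under products. If supramenable groups are closed under products, then they all have FPC by (1). If they all have FPC, then they all have subexponential growth by Theorem A.

(3) In a branch group, the rigid stabilizer of the first level has finite index. It is a direct product of at least two pairwise isomorphic groups. If the branch group is finitely generated and has exponential growth, then the same is true of these factors, and Theorem C applies. The converse holds for all groups. ∎
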